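\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{cord}{Corollary D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\uc}{\mathbb{S}}
\newcommand{\ol}{\overline}
\newcommand{\cd}{\overline{\D}}
\newcommand{\sm}{\setminus}
\newcommand{\e}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ta}{\theta}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\inn}{\mathrm{in}}

\begin{document}

\title[Siegel disks and locally connected models]{Siegel disks and a criterion for non-degenerate locally connected models of Julia sets}
\author{Claude}
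\date{Autonomous unpublished manuscript}

\begin{abstract}
A connected polynomial Julia set has a \emph{finest locally connected model}, which may be a single point. We show that the model is non-degenerate if and only if the filled Julia set has interior or the Julia set has infinitely many periodic cutpoints. In particular, any non-degenerate periodic subcontinuum without Cremer points forces a non-degenerate model. The main step is to prove that the linearizing coordinate of a Siegel disk extends to a monotone map of the filled Julia set onto the closed unit disk. It follows that the boundary of a polynomial Siegel disk is decomposable, contains no periodic point, and has exactly two complementary domains. It also follows that, under Herman's arithmetic condition, every cycle of polynomial Siegel disks has a critical point on its boundary.
\end{abstract}

\maketitle

\section{Introduction}

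One way to describe a complicated continuum is to shrink some of its subcontinua to points until the quotient becomes locally connected. For polynomial Julia sets there is a most economical way of doing this, but even it may leave only one point. The aim of this paper is to determine exactly when that happens.

\begin{defn}[Finest models]
A continuous map is \emph{monotone} if all its point-preimages (\emph{fibers}) are connected. A monotone map $\mu$ of a continuum $X$ onto a locally connected continuum $L$ is \emph{finest} if every monotone map of $X$ onto a locally connected continuum factors through $\mu$. Then $L$ is called the \emph{finest locally connected model} of $X$. It is \emph{non-degenerate} if it has more than one point.
\end{defn}

All polynomials below have degree at least two. We write $J(P)$ and $K(P)$ for the Julia set and the filled Julia set of $P$. A periodic point with multiplier $e^{2\pi i\ta}$, where $\ta$ is irrational, is a \emph{Siegel point} if the return map is linearizable near it, and a \emph{Cremer point} otherwise. The Fatou component of a Siegel point is a \emph{Siegel disk} with \emph{rotation number} $\ta$.

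Kiwi \cite{kiw04} proved that if $J(P)$ is connected and $P$ has neither Siegel nor Cremer points, then $P|_{J(P)}$ is monotonically semiconjugate to a \emph{topological polynomial}, that is, to the map induced by $z^d$ on the quotient of the circle by an invariant lamination. Blokh, Curry and Oversteegen then treated arbitrary polynomials.

\begin{thm}[\cite{bco11}]\label{t:model}
If $J(P)$ is connected, then it has a finest locally connected model, and the finest map semiconjugates $P|_{J(P)}$ to a topological polynomial.
\end{thm}

The model is a point if, for instance, $P$ is quadratic with a fixed Cremer point \cite{bo10}. Two earlier results address non-degeneracy. A point is \emph{bi-accessible} if at least two external rays land on it.

\begin{thm}[\cite{bco11}, Section 5]\label{t:bco}
The model of a connected Julia set $J(P)$ is non-degenerate if and only if $P$ has an attracting or parabolic cycle, or infinitely many bi-accessible periodic points, or a ``Siegel configuration''.
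\end{thm}

A Siegel configuration is a certain pattern of impressions of external rays. We will not need its definition. The second result is due to Blokh, Oversteegen and Timorin, who derive it from a theorem on ``strategically placed'' subcontinua.

\begin{thm}[\cite{bot16}, Theorem B]\label{t:bot}
Let $J(P)$ be connected, and let a continuum $J^*\subset J(P)$ be the Julia set of a polynomial-like restriction of an iterate of $P$. If the model of $J^*$ is non-degenerate, then so is the model of $J(P)$.
\end{thm}

Neither theorem tells whether a Siegel disk forces a non-degenerate model. The obstacle is the topology of its boundary. Rogers \cite{rog92} proved that this boundary either has a monotone decomposition onto a circle or is an indecomposable continuum. As far as we know, the second case has not been excluded for general polynomials; see the discussion in \cite{cr16}. The boundary is known to be a Jordan curve for rotation numbers of bounded type \cite{zha11}, for almost every rotation number \cite{zha12}, and for quadratic polynomials of high type \cite{che17,sy16}. A priori bounds near a neutral fixed point are available for all quadratic polynomials \cite{dl22} and for polynomials of Zakeri type \cite{dlz26}. In the present paper we show that every polynomial Siegel disk survives in the model.

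\section{Statement of main results and applications}

Let $\D$ be the open unit disk and $\uc$ its boundary. Our main analytic result is the following.

\begin{thma}
Let $\Delta$ be a periodic Siegel disk of a polynomial $P$, and let $K$ be the component of $K(P)$ containing $\Delta$. Then any conformal isomorphism $\Delta\to\D$ extends to a monotone map $\Psi:K\to\cd$ with $\Psi(K\sm\Delta)=\uc$. The map $\Psi$ is constant on each Fatou component in $K\sm\Delta$, and it restricts to a monotone map of $\partial K$ onto $\uc$.
\end{thma}

For attracting and parabolic components, compare the description of limbs by Roesch and Yin \cite{ry08}.

We prove Theorem A by classical function theory when the rotation number satisfies the Brjuno condition. By a recent theorem of Dudko, Luo and Zhang \cite{dlz26}, stated below as Theorem~\ref{t:dlz}, every polynomial Siegel disk has such a rotation number. This is our only use of their preprint.

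Theorem A leads to a criterion that involves no impressions and no auxiliary models.

\begin{thmb}
Suppose that $J(P)$ is connected. Its finest locally connected model is non-degenerate if and only if $K(P)$ has non-empty interior or $J(P)$ has infinitely many periodic cutpoints.
\end{thmb}

The new part of Theorem B is that a Siegel disk is always sufficient. Theorem~\ref{t:bot} follows from Theorem B (see Subsection~\ref{ss:conn}). Moreover, in the absence of Cremer points on the subcontinuum, both hypotheses of Theorem~\ref{t:bot} can be dropped: it need not be polynomial-like, and nothing need be known about its model. Call a continuum $Y$ \emph{periodic} if $P^n(Y)\subset Y$ for some $n>0$.

\begin{thmc}
Suppose that $J(P)$ is connected and contains a non-degenerate periodic continuum without Cremer points. Then the finest locally connected model of $J(P)$ is non-degenerate. In particular, this holds if $P$ has no Cremer points.
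\end{thmc}

Example~\ref{e:cremer} shows that Cremer points cannot be allowed here, even if the periodic continuum has a non-degenerate model of its own.

Theorem A also answers several questions on the boundaries of Siegel disks. \emph{Herman's class} $\mathcal H$ consists of the irrational $\ta$ such that every analytic circle diffeomorphism with rotation number $\ta$ is analytically linearizable. It contains all Diophantine numbers.

\begin{cord}
Let $\Delta$ be a periodic Siegel disk of a polynomial $P$.
\begin{enumerate}
\item The impressions of the prime ends of $\Delta$ are pairwise disjoint and are the fibers of a monotone map $\partial\Delta\to\uc$. In particular, $\partial\Delta$ is decomposable.
\item There are no periodic points in $\partial\Delta$. In particular, $\partial\Delta\ne J(P)$.
\item The set $\C\sm\ol\Delta$ is connected.
\item If the rotation number is in $\mathcal H$, then the boundary of some disk in the cycle of $\Delta$ contains a critical point of $P$.
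\end{enumerate}
\end{cord}

Claim (4) was proved by Herman \cite{her85} for unicritical polynomials and by Ch\'eritat and Roesch \cite{cr16} for polynomials with two finite critical values. We do not prove the conjecture of Douady and Sullivan that $\partial\Delta$ is a Jordan curve. That would require showing that the fibers in (1) are points.

Subsection~\ref{ss:non-conn} extends Theorem B to disconnected Julia sets.

\section{Proof of Theorem A}

We uniformize the domains bounded by equipotentials and show that the Riemann maps converge uniformly on $K$. In these coordinates $P$ is a Blaschke product, close to a rotation away from its zeros. The danger is that a long thin tongue of one domain might run along the boundary of an earlier one. We block such tongues by short paths through preimages of the Siegel point. These paths play a role similar to that of the chains of preimages of the Siegel disk in \cite{pet96}. Estimating conformal radii scale by scale and summing against the Brjuno series is familiar from \cite{yoc95,bc04}.

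\subsection{Basic definitions}\label{ss:basic}

In this subsection and the next one, $P$ has degree $d$ and connected filled Julia set $K$. The origin is a fixed Siegel point with multiplier $\la=e^{2\pi i\ta}$ and Siegel disk $\Delta$. All constants depend only on $d$. We write $\cd(c,r)$ for the closed disk with center $c$ and radius $r$, and $\rho$ for the hyperbolic distance in $\D$ with density $2/(1-|w|^2)$.

\begin{defn}[Equipotential coordinates]
Let $\Phi:\C\sm K\to\C\sm\cd$ be a B\"ottcher map, and for $k\ge0$ put
\[D_k=K\cup\{z\in\C\sm K:\ \log|\Phi(z)|<d^{-k}\}.\]
Let $\psi_k:\ol{D_k}\to\cd$ be the Riemann map of the Jordan domain $D_k$ with $\psi_k(0)=0$ and $\psi_k'(0)>0$. Set
\[\e_k=\log\frac{\psi_k'(0)}{\psi_{k-1}'(0)},\qquad
M(k,m)=\max_{\ol{D_m}}|\psi_k-\psi_m|\quad(k\le m).\]
\end{defn}

We have $\ol{D_k}\subset D_{k-1}$, $P^{-1}(D_{k-1})=D_k$ and $\bigcap D_k=K$. For $k\le l\le m$ we have $M(k,m)\le M(k,l)+M(l,m)$. By the Schwarz lemma, $|\psi_k|\le|\psi_m|$ on $\ol{D_m}$ for $k\le m$.

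Let $z_1,\dots,z_{d-1}$ be the non-zero preimages of $0$, listed with multiplicity. Put
\[Z_k=\{\psi_k(z_1),\dots,\psi_k(z_{d-1})\},\qquad B_k=\psi_{k-1}\circ P\circ\psi_k^{-1}.\]

\begin{lem}\label{l:blaschke}
We have $\e_k=-\sum_i\log|\psi_k(z_i)|$. The numbers $\e_k$ are positive and non-increasing, and they tend to $0$. For $w\in\cd\sm Z_k$,
\[|B_k(w)-\la w|\le\frac{2\e_k}{\dist(w,Z_k)}.\]
\end{lem}

\begin{proof}
The map $B_k$ is a Blaschke product of degree $d$ with zeros $0$ and $a_i=\psi_k(z_i)$, and $B_k'(0)=\la e^{-\e_k}$. Therefore
\[B_k(w)=\la w\prod_i b_{a_i}(w),\qquad b_a(w)=\frac{|a|}{a}\cdot\frac{a-w}{1-\bar aw},\]
and $e^{-\e_k}=\prod|a_i|$. Each $|\psi_k(z_i)|$ increases with $k$, so $\e_k$ does not increase. Since $\Delta\subset D_k$, the derivatives $\psi_k'(0)$ are bounded, and so $\e_k\to0$. Finally, on $\cd$ we have
\[|1-b_a(w)|=\frac{(1-|a|)\,\bigl|a+|a|w\bigr|}{|a|\,|1-\bar aw|}\le\frac{2(1-|a|)}{|w-a|}.\]
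It remains to use $|1-\prod b_{a_i}|\le\sum|1-b_{a_i}|$ and $\sum(1-|a_i|)\le\e_k$.
\end{proof}

The next lemma compares two consecutive coordinates.

\begin{lem}\label{l:step}
There are constants $C_0\ge2$ and $0<\kappa\le1/2$ such that $M(k-1,k)\le C_0\e_k^\kappa$ for all $k\ge1$.
\end{lem}

\begin{proof}
Put $f=\psi_{k-1}\circ\psi_k^{-1}$. We first show that $f$ is uniformly H\"older on $\cd$. Let $t=d^{-(k-1)}$. The map $\psi_{k-1}\circ\Phi^{-1}$ is univalent on $\{0<\log|\zeta|<t\}$ and takes the outer boundary circle to $\uc$. By reflection it extends to a univalent map $S$ of $A=\{0<\log|\zeta|<2t\}$ into $\C\sm\{0\}$.

Let $h:A\to A$ preserve arguments and act on $\log|\zeta|$ by the homeomorphism that is the identity outside $[t/2d,\,3t/2]$, sends $t$ to $t/d$, and is affine on $[t/2d,\,t]$ and $[t,\,3t/2]$. Then $h$ is $2d$-quasiconformal. Extending $S\circ h\circ S^{-1}$ by the identity, we get a $2d$-quasiconformal homeomorphism $F$ of $\C$ with $F(0)=0$ and $F(\D)=f(\D)$. Since $|F(1)|\le1$, the map $F$ is uniformly H\"older on $\cd$. So is the $2d$-quasiconformal self-map $F^{-1}\circ f$ of $\D$, by Mori's theorem (see \cite{ahl06}). Hence
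\[|f(w)-f(w')|\le C|w-w'|^\alpha\quad\text{on }\cd\]
for some constants $C$ and $0<\alpha\le1$.

We may assume that $\e=\e_k<1$. The function $u(w)=\log(f(w)/w)$ has negative real part and $u(0)=-\e$. Thus $|f(w)-w|\le|u(w)|\le2\e/(1-|w|)$. Comparing any $w\in\cd$ with $(1-\sqrt\e)w$, we obtain $|f(w)-w|\le C\e^{\alpha/2}+3\sqrt\e$.
\end{proof}

We also need a consequence of the Schwarz--Pick lemma.

\begin{lem}\label{l:radius}
Let $f:\D\to\D$ be holomorphic with $f(0)=0$. Suppose that $0<|a|<1$, $A\ge1$ and $|f(a)|\ge|a|^A$. Then $|f'|\le A$ on the segment $[0,a]$.
\end{lem}

\begin{proof}
Put $T(w)=(1-|w|)/(1+|w|)=e^{-\rho(0,w)}$. If $|w|=e^{-s}$, then $T(w)=\tanh(s/2)$. By concavity of $\tanh$ we get $T(f(a))\le A\,T(a)$. For $w\in[0,a]$ it follows that
\[\rho(0,f(w))\ge\rho(0,f(a))-\rho(w,a)\ge\rho(0,w)-\log A.\]
Thus $T(f(w))\le A\,T(w)$. As $|f(w)|\le|w|$, we conclude that
\[|f'(w)|\le\frac{1-|f(w)|^2}{1-|w|^2}=\frac{T(f(w))\,(1+|f(w)|)^2}{T(w)\,(1+|w|)^2}\le A.\qedhere\]
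\end{proof}

\subsection{The main estimate}

Let $q$ be the denominator of a continued fraction convergent of $\ta$, and put $\delta=q^{-3}$. We assume throughout that $q$ exceeds a sufficiently large constant.

\begin{defn}[Slow pairs]
A pair of integers $(k,m)$ with $q<k\le m$ is \emph{$q$-slow} if there is $\e>0$ such that $C_0\e^\kappa\le\delta$ and
\[\e/2\le\e_j\le\e\qquad\text{for all } k-q\le j\le m.\]
\end{defn}

Our goal is to show that $M(k,m)=O(1/q)$ for a $q$-slow pair, however large $m-k$ may be. Fix such a pair. For $k-q\le j\le m$, Lemma~\ref{l:step} gives
\begin{equation}\label{e:steps}
M(j-1,j)\le\delta,\qquad\e_j\le\delta^2.
\end{equation}
Let $N_j$ be the open $\delta$-neighborhood of $Z_j$. It lies in $\{|w|>1-2\delta\}$, and its components have diameter at most $2(d-1)\delta$. By Lemma~\ref{l:blaschke},
\begin{equation}\label{e:rot}
|B_j(w)-\la w|\le2\delta\qquad\text{for } w\in\cd\sm N_j.
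\end{equation}

\begin{lem}\label{l:paths}
Let $k-q\le j\le m$, and let $\beta$ be a path in $\cd$.
\begin{enumerate}
\item If $\beta\not\subset N_j$ and $B_j(\beta)\subset\cd(\la c,r)$, then $\beta\subset\cd(c,r+2d\delta)$.
\item If $\beta$ starts in $Z_j$ and $\dist(B_j(\beta),\la Z_j)>3\delta$, then the diameter of $\beta$ is at most $2d\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{e:rot}, $\beta\sm N_j\subset\cd(c,r+2\delta)$. Any other point of $\beta$ lies in a component of $N_j$ whose boundary meets $\beta$. Hence it is within $2(d-1)\delta$ of $\beta\sm N_j$.

(2) By \eqref{e:rot}, $B_j$ sends $\cd\cap\partial N_j$ to within $3\delta$ of $\la Z_j$. Hence $\beta$ misses $\partial N_j$ and stays in one component of $N_j$.
\end{proof}

The paths that will block the tongues are of the following kind.

\begin{defn}[Spokes]
Let $j<l$. A \emph{$(j,l)$-spoke} is a path $\ga$ in $\ol{D_j}$ which ends on $\partial D_j$ and consists of an \emph{inner part} $\ga^\inn\subset\ol{D_l}$ followed by an \emph{outer part} disjoint from $D_l$. A spoke need not be simple.
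\end{defn}

Since $P$ is a branched covering, a path starting at $P(x)$ has at least one lift starting at $x$. Any lift of a $(j-1,l-1)$-spoke is a $(j,l)$-spoke.

\begin{lem}\label{l:spokes}
Let $(k,m)$ be $q$-slow with $k<m$. Put $\eta=1/(8d)$ and $r=3d/q$, and suppose that
\begin{equation}\label{e:apriori}
M(k-s,m-s)\le\eta\qquad\text{for } 1\le s\le q.
\end{equation}
Then there are points $u,v$ with $1-\delta\le|u|\le|v|<1$ and $(k,m)$-spokes $\ga_0,\dots,\ga_{q-1}$ with initial points $x_i$ such that
\[|\psi_m(x_i)|\le1-\frac1{2q},\quad
\psi_k(\ga_i)\subset\cd(\la^{-i}u,r),\quad
\psi_m(\ga_i^\inn)\subset\cd(\la^{-i}v,r).\]
\end{lem}

\begin{proof}
By Lemma~\ref{l:blaschke}, one of the points $z_1,\dots,z_{d-1}$, call it $z_*$, satisfies $-\log|\psi_m(z_*)|\ge\e/(2d)$. Then
\begin{equation}\label{e:marker}
\frac{\e}{2d}\le-\log|\psi_j(z_*)|\le\e\qquad\text{for } k-q\le j\le m.
\end{equation}
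Put $u=\psi_k(z_*)$ and $v=\psi_m(z_*)$. Fix $0\le i<q$, and write $k'=k-i$ and $m'=m-i$. We construct a $(k',m')$-spoke through $z_*$ and lift it $i$ times.

\smallskip\noindent\emph{Step 1: a short spoke starting at $z_*$.}
The set $\la Z_{k'}\cup\la Z_{m'}$ has at most $2d-2$ points, each of modulus at least $1/2$. Choose $\xi\in\uc$ whose argument differs from all their arguments by at least $\pi/(2d)$. Then these points are at distance at least $4\eta$ from the radius $[0,\xi]$.

Let $y$ be the point of $\ol{D_{m'-1}}\cap\psi_{k'-1}^{-1}([0,\xi])$ at which $|\psi_{k'-1}|$ is largest. Define a $(k'-1,m'-1)$-spoke $\beta$ as follows. Its inner part goes from $0$ to $y$ along a straight segment in the coordinate $\psi_{m'-1}$. Its outer part goes from $y$ to $\partial D_{k'-1}$ along $[0,\xi]$ in the coordinate $\psi_{k'-1}$. By \eqref{e:apriori}, $\psi_{m'-1}(\beta^\inn)$ lies within $\eta$ of $[0,\xi]$, and hence $\psi_{k'-1}(\beta)$ lies within $2\eta$ of $[0,\xi]$.

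Let $\beta_*$ be a lift of $\beta$ starting at $z_*$. Since $2\eta>3\delta$, Lemma~\ref{l:paths}(2) applies to $\psi_{k'}(\beta_*)$ and to $\psi_{m'}(\beta_*^\inn)$. Both have diameter at most $2d\delta$.

\smallskip\noindent\emph{Step 2: extending it inward.}
Put $a=\psi_{m'}(z_*)$. Precede $\beta_*$ by the $\psi_{m'}$-preimage of the segment from $(1-1/q)a$ to $a$. This gives a $(k',m')$-spoke $\ga$ whose initial point $x$ satisfies $|\psi_{m'}(x)|\le1-1/q$. By \eqref{e:marker} and Lemma~\ref{l:radius}, the derivative of $\psi_{k'}\circ\psi_{m'}^{-1}$ on $[0,a]$ is at most $2d$ in modulus. Therefore
\[\psi_{k'}(\ga)\subset\cd(\psi_{k'}(z_*),2d/q),\qquad
\psi_{m'}(\ga^\inn)\subset\cd(\psi_{m'}(z_*),2d/q).\]
By \eqref{e:steps}, the centers of these two disks are within $q\delta$ of $u$ and $v$, respectively.

\smallskip\noindent\emph{Step 3: rotating it.}
Suppose that we have a $(j-1,l-1)$-spoke, where $k-q<j<l\le m$, whose initial point $x$ satisfies $|\psi_{l-1}(x)|\le1-1/(2q)$. Put $w_0=\la^{-1}\psi_{l-1}(x)$. The disk $\cd(w_0,3\delta)$ lies in $\{|w|\le1-2\delta\}$. By \eqref{e:rot} and Rouch\'e's theorem it contains a solution of $B_l(w)=\la w_0$. So $x$ has a preimage $x'$ with
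\[|\psi_j(x')|\le|\psi_l(x')|\le|\psi_{l-1}(x)|+3\delta\le1-2\delta.\]
In particular, $\psi_j(x')\notin N_j$ and $\psi_l(x')\notin N_l$. Lift the spoke starting at $x'$. Apply Lemma~\ref{l:paths}(1) to the whole lift in the coordinate $\psi_j$, and to its inner part in the coordinate $\psi_l$. In each case the center of the containing disk is multiplied by $\la^{-1}$, and its radius grows by at most $2d\delta$.

Apply this operation $i$ times to $\ga$. This is possible because $1-1/q+3q\delta\le1-1/(2q)$. The result is the required spoke $\ga_i$, since $2d/q+q\delta+2dq\delta\le r$.
\end{proof}

Two spokes on opposite sides of a point locate it in both coordinates.

\begin{lem}\label{l:trap}
There is a constant $C_*$ such that $M(k,m)\le C_*/q$ under the assumptions of Lemma~\ref{l:spokes}.
\end{lem}

\begin{proof}
Put $f=\psi_k\circ\psi_m^{-1}$, and take $w$ with $1-1/(2q)<|w|<1$. Since $|\ta-p/q|<1/q^2$ for some $p$ coprime to $q$, every arc of $\uc$ of length $6\pi/q<4r$ contains a point $\la^{-i}v/|v|$ with $0\le i<q$. Hence there are $i,j$ such that $\la^{-i}v$ and $\la^{-j}v$ lie on opposite sides of the radius through $w$, at angular distance between $2r$ and $6r$ from it. The disks $\cd(\la^{-i}v,r)$ and $\cd(\la^{-j}v,r)$ are then disjoint from the line through $0$ and $w$.

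Let $\sigma$ be the straight segment from $\psi_m(x_i)$ to $\psi_m(x_j)$. It has length at most $14r$ and lies in $\cd(0,1-1/(2q))$. Thus it crosses the segment $[0,w]$ exactly once, transversally, and its hyperbolic length is at most $14r\cdot4q=168d$. The arc $f(\sigma)$ has no greater hyperbolic length, and it starts within $2r$ of $\uc$. So its Euclidean diameter is bounded by a constant times $r$. Consequently the path
\[\Gamma=\psi_k(\ga_i)\cup f(\sigma)\cup\psi_k(\ga_j),\]
whose endpoints are on $\uc$, lies in a disk $O=\cd(\la^{-i}u,C_1/q)$. As $q$ is large, $0\notin O$. Close up $\Gamma$ by a subarc of $\uc\cap O$ to obtain a loop in $O$.

Consider the arc $f([0,w])\subset\psi_k(D_m)$. It misses $\uc$. It misses the $\psi_k$-images of the outer parts of the spokes, since those parts avoid $D_m$. It misses the images of the inner parts by the choice of $i$ and $j$. It crosses $f(\sigma)$ exactly once, transversally. Hence the loop has different winding numbers about $0$ and $f(w)$. The winding number about any point outside $O$ is zero, so $f(w)\in O$.

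We have shown that $|f(w)-\la^{-i}u|\le C_1/q$, while $|w-\la^{-i}v|\le7r$. Put $\omega=u/v$, so that $1-\delta\le|\omega|\le1$. Then
\[|f(w)-\omega w|\le C_2/q,\qquad C_2=C_1+21d.\]
This holds for all $w\in\D$ near $\uc$, hence on $\cd$ by the maximum principle. In particular, $|f'(0)-\omega|\le C_2/q$. Since $f'(0)>0$, it follows that $|1-\omega|\le\delta+2C_2/q$. Thus $|f(w)-w|\le(3C_2+1)/q$ on $\cd$.
\end{proof}

The conclusion of Lemma~\ref{l:trap} is much stronger than the assumption \eqref{e:apriori}. This allows us to remove that assumption.

\begin{prop}\label{p:main}
There is a constant $q_*$ such that if $q\ge q_*$ and $(k,m)$ is $q$-slow, then $M(k,m)\le C_*/q$.
\end{prop}

\begin{proof}
Fix $k$ and use induction on $m$, noting that $(k,l)$ is $q$-slow for $k\le l\le m$. The case $m=k$ is trivial. Let $m>k$ and $1\le s\le q$. If $m-s\le k$, then $M(k-s,m-s)\le q\delta$ by \eqref{e:steps}. Otherwise, by \eqref{e:steps} and the induction hypothesis,
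\[M(k-s,m-s)\le M(k-s,k)+M(k,m-s)\le q\delta+C_*/q.\]
For large $q$ both bounds are at most $\eta$. So \eqref{e:apriori} holds, and Lemma~\ref{l:trap} applies.
\end{proof}

\subsection{Proof of Theorem A}

Let $q_n$ be the denominators of the convergents of $\ta$. The \emph{Brjuno condition} is
\begin{equation}\label{e:brjuno}
\sum_n\frac{\log q_{n+1}}{q_n}<\infty.
\end{equation}
The following theorem is due to Yoccoz \cite{yoc95} in degree two. Its proof in general uses a reduction by Buff, Ch\'eritat and Roesch \cite{bcr26}.

\begin{thm}[\cite{dlz26}, Theorem I]\label{t:dlz}
If a polynomial has a fixed Siegel point with rotation number $\ta$, then $\ta$ satisfies \eqref{e:brjuno}.
\end{thm}

We will also use the following standard fact; see \cite[Section 2.4]{cr16} and the Straightening Theorem of \cite{dh85}.

\begin{lem}\label{l:straight}
Let $K$ be a non-degenerate component of $K(P)$ with $P^n(K)\subset K$. Then $P^n|_K$ is conjugate to a polynomial on its connected filled Julia set, by a homeomorphism of neighborhoods that is conformal in the interior of $K$.
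\end{lem}

\begin{proof}[Proof of Theorem A]
By Lemma~\ref{l:straight} we may work in the setting of Subsection~\ref{ss:basic}. It suffices to extend one conformal isomorphism $\Delta\to\D$.

\smallskip\noindent\emph{Convergence.}
By Lemma~\ref{l:blaschke}, the sets
\[I_j=\{k:\ 2^{-j-1}<\e_k\le2^{-j}\}\]
are consecutive finite intervals of integers, possibly empty. For large $j$, let $q(j)$ be the largest $q_n$ with $C_02^{-\kappa j}\le q_n^{-3}$. Then $q(j)\to\infty$. If $q(j)=q_n$, then $2^{\kappa j}<C_0q_{n+1}^3$, so there are $O(\log q_{n+1})$ such $j$. By Theorem~\ref{t:dlz},
\[\sum_j\frac1{q(j)}<\infty.\]

Let $j$ be large, $I_j=[a,b]$, $q=q(j)$ and $l\in I_j$. Lemma~\ref{l:step} gives $M(a-1,l)\le(q+1)q^{-3}$ if $l\le a+q$. If $l>a+q$, then $(a+q,l)$ is $q$-slow and Proposition~\ref{p:main} applies. In either case
\[M(a-1,l)\le(C_*+1)/q(j).\]
For $k\in I_j$ and $m\ge k$, compare both $\psi_k$ and $\psi_m$ with $\psi_{a-1}$ on $\ol{D_m}$. This gives
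\[M(k,m)\le2(C_*+1)\sum_{j'\ge j}\frac1{q(j')}.\]
Hence $\tau_k=\sup_{m\ge k}M(k,m)$ tends to $0$. The maps $\psi_k$ therefore converge uniformly on $K$ to a continuous map $\Psi:K\to\cd$, and $|\Psi-\psi_k|\le\tau_k$.

\smallskip\noindent\emph{The limit.}
By Carath\'eodory's kernel theorem, the maps $\psi_k^{-1}$ converge locally uniformly on $\D$ to a conformal isomorphism $\phi:\D\to\Delta$, and $\Psi|_\Delta=\phi^{-1}$. If $z\in K$ and $|\Psi(z)|<1$, then
\[z=\lim\psi_k^{-1}(\psi_k(z))=\phi(\Psi(z))\in\Delta.\]
Thus $\Psi(K\sm\Delta)\subset\uc$, and $\Psi(\partial\Delta)=\uc$ by compactness. On any other bounded Fatou component, $\Psi$ is holomorphic with modulus one, hence constant.

\smallskip\noindent\emph{Monotonicity.}
Let $\xi\in\uc$ and $F=\Psi^{-1}(\xi)$. The continua $F_m=\psi_m^{-1}(\cd\cap\cd(\xi,\tau_m))$ contain $F$. A subsequence of them converges in the Hausdorff metric to a continuum $F'$ with $F\subset F'\subset K$. For $m\ge k$ we have $|\psi_k-\xi|\le\tau_k+\tau_m$ on $F_m$. Hence $|\psi_k-\xi|\le\tau_k$ on $F'$ for every $k$, and so $F'=F$. Thus $F$ is connected.

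Finally, $F$ contains the closure of every Fatou component that it meets. Suppose that $F\cap\partial K$ is the union of disjoint non-empty compact sets $E_1$ and $E_2$. The boundary of each Fatou component in $F$ is connected, so it lies in one set $E_i$. Add the component to that set. The two enlarged sets are closed: if points of components added to $E_i$ converge to $z\in\partial K$, then the segments joining these points to $z$ meet $E_i$, and so $z\in E_i$. This separates $F$, a contradiction. Hence $\Psi|_{\partial K}$ is monotone.
\end{proof}

\section{Applications}

We now combine Theorem A with known facts about periodic points.

\subsection{Preliminaries from complex dynamics}

A polynomial has finitely many non-repelling cycles. By Sullivan's theorem it has no wandering Fatou components, and $K(P)$ has interior exactly when $P$ has an attracting, parabolic or Siegel cycle \cite{mil06}.

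Suppose that $K(P)$ is connected and $y$ is a repelling periodic point. Then the external rays landing on $y$ form a finite non-empty set, and all of them are periodic \cite[Section 18]{mil06}. Their number equals the number of components of $K(P)\sm\{y\}$ \cite[Theorem 6.6]{mcm94}.

We need two fixed point theorems, which we state only in the generality required.

\begin{thm}[\cite{bfmot13}, Sections 7.2 and 7.5]\label{t:fixed}
\mbox{}
\begin{enumerate}
\item A topological polynomial whose topological Julia set is a non-degenerate dendrite has infinitely many periodic cutpoints.
\item Suppose that $K(P)=J(P)$ is connected, and let $Y\subset J(P)$ be a non-degenerate continuum with $P(Y)\subset Y$. Then $Y$ contains a fixed Cremer point, or a repelling fixed point on which no fixed external ray lands.
\end{enumerate}
\end{thm}

\subsection{Main applications in the connected case}\label{ss:conn}

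The next lemma is a special case of a result in \cite[Section 7.5]{bfmot13}. We include the short deduction.

\begin{lem}\label{l:point}
Suppose that $K(P)=J(P)$ is connected and has finitely many periodic cutpoints. Then every periodic continuum $Y\subset J(P)$ without Cremer points is a singleton.
\end{lem}

\begin{proof}
All periodic points in $Y$ are repelling. Choose $n$ so that $P^n(Y)\subset Y$ and $P^n$ fixes each of the finitely many rays landing on repelling periodic cutpoints. A fixed point of $P^n$ in $Y$ is either a cutpoint of $J(P)$ or the landing point of exactly one ray. In both cases the rays landing on it are fixed by $P^n$. Now apply Theorem~\ref{t:fixed}(2) to $P^n$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $P$ has a Siegel disk, then by Theorem A there is a monotone map of $J(P)$ onto a circle. It factors through the finest map, so the model is non-degenerate. If $P$ has an attracting or parabolic cycle, apply Theorem~\ref{t:bco}. If $K(P)=J(P)$ has infinitely many periodic cutpoints, then all but finitely many of them are repelling, hence bi-accessible. Theorem~\ref{t:bco} applies again.

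For the converse we follow \cite{bco11}. Suppose that $K(P)=J(P)$ has finitely many periodic cutpoints, but the finest map $\mu:J(P)\to L$ is not constant. A simple closed curve in $L$ would give two subcontinua of $J(P)$ with disconnected intersection. Their union would separate the plane, and $K(P)$ would have interior. So $L$ is a dendrite.

By Theorems~\ref{t:model} and \ref{t:fixed}(1), $L$ has infinitely many periodic cutpoints. The fibers over them are disjoint periodic continua, each of which separates $J(P)$. All but finitely many of these fibers contain no Cremer point, so they are singletons by Lemma~\ref{l:point}. Thus $J(P)$ has infinitely many periodic cutpoints, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
If the model were degenerate, then by Theorem B the hypotheses of Lemma~\ref{l:point} would hold. The given continuum would then be a point. For the last claim, take the continuum to be $J(P)$.
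\end{proof}

To recover Theorem~\ref{t:bot}, we may assume by Theorem B that $K(P)=J(P)$. Theorem B, applied to the straightening of the polynomial-like map, shows that $J^*$ has infinitely many periodic cutpoints. A repelling periodic cutpoint of an invariant subcontinuum is bi-accessible \cite[Main Theorem]{bot20}, so $J(P)$ has infinitely many periodic cutpoints too.

In contrast, Theorem~\ref{t:bot} fails for arbitrary invariant continua.

\begin{exa}\label{e:cremer}
Let $P(z)=z^2+c$ have a fixed Cremer point. There is a non-degenerate continuum $H\subset J(P)$ which contains $0$, is a union of arcs, and is mapped homeomorphically onto itself \cite[Section 1]{dl22} (see \cite{che17} for high type). Take an arc $I\subset H$ with endpoint $0$, and put $Y=H\cup(-I)$. Then $P(Y)\subset Y$. Since $P|_H$ is injective, $H\cap(-I)=\{0\}$. Collapsing $H$ gives a monotone map of $Y$ onto an arc, so the model of $Y$ is non-degenerate. Yet the model of $J(P)$ is a point \cite{bo10}.
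\end{exa}

\subsection{Boundaries of Siegel disks}

We use the following theorem of Rogers, which is reproved in \cite{cr16}.

\begin{thm}[\cite{rog98}]\label{t:rogers}
If $\Delta$ is a fixed Siegel disk of a polynomial with rotation number in $\mathcal H$, then there is a critical point in $\ol\Delta$ or in a bounded component of $\C\sm\ol\Delta$.
\end{thm}

\begin{proof}[Proof of Corollary D]
Let $n$ be the period of $\Delta$, and let $\la$ be the multiplier of its Siegel point. Take $\Psi$ from Theorem A, vanishing at that point. By continuity,
\begin{equation}\label{e:semi}
\Psi\circ P^n=\la\Psi\quad\text{on }\ol\Delta.
\end{equation}

(1) The impression of the prime end $\xi\in\uc$ is the continuum of all limits of sequences $z_j\in\Delta$ with $\Psi(z_j)\to\xi$. As $\Psi$ is continuous, it equals $\partial\Delta\cap\Psi^{-1}(\xi)$. The preimages in $\partial\Delta$ of two closed half-circles are proper subcontinua that cover $\partial\Delta$.

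(2) This follows from \eqref{e:semi}, since an irrational rotation of $\uc$ has no periodic points.

(3) A bounded component $V$ of $\C\sm\ol\Delta$ is a Fatou component in $K\sm\Delta$ with $\partial V\subset\partial\Delta$. By Theorem A, $\Psi$ takes a single value $\xi\in\uc$ on $\ol V$. By \eqref{e:semi}, the boundary of $P^{nj}(V)$ lies in $\Psi^{-1}(\la^j\xi)$. Hence the components $P^{nj}(V)$ are pairwise distinct, contrary to Sullivan's theorem.

(4) By (3) and Theorem~\ref{t:rogers}, $P^n$ has a critical point in $\ol\Delta$, necessarily on $\partial\Delta$. By the chain rule, $P$ has a critical point on $\partial P^i(\Delta)$ for some $0\le i<n$.
\end{proof}

\subsection{Models for non-connected spaces}\label{ss:non-conn}

A compactum is \emph{finitely Suslinian} if every sequence of pairwise disjoint subcontinua has diameters tending to zero. Every polynomial Julia set has a finest monotone image of this kind \cite{bco13}. This image is called \emph{non-degenerate} if one of its components is not a point. By \cite[Theorem 6]{bco13}, this happens exactly when some periodic component of $J(P)$ has a non-degenerate finest locally connected model.

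\begin{thm}
Let $P$ be any polynomial. The finest finitely Suslinian model of $J(P)$ is non-degenerate if and only if $K(P)$ has non-empty interior or some periodic component of $J(P)$ has infinitely many periodic cutpoints.
\end{thm}

\begin{proof}
The components of $J(P)$ are the boundaries of the components of $K(P)$. By Sullivan's theorem, $K(P)$ has interior if and only if one of its periodic components does. By Lemma~\ref{l:straight}, Theorem B applies to every non-degenerate periodic component. The claim now follows from \cite[Theorem 6]{bco13}.
\end{proof}

\begin{thebibliography}{BFMOT13}

\bibitem[Ahl06]{ahl06} L. Ahlfors, \emph{Lectures on quasiconformal mappings}, 2nd ed., Amer. Math. Soc., 2006.

\bibitem[BCO11]{bco11} A. Blokh, C. Curry, L. Oversteegen, \emph{Locally connected models for Julia sets}, Adv. Math. \textbf{226} (2011), 1621--1661.

\bibitem[BCO13]{bco13} A. Blokh, C. Curry, L. Oversteegen, \emph{Finitely Suslinian models for planar compacta with applications to Julia sets}, Proc. Amer. Math. Soc. \textbf{141} (2013), 1437--1449.

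\bibitem[BFMOT13]{bfmot13} A. Blokh, R. Fokkink, J. Mayer, L. Oversteegen, E. Tymchatyn, \emph{Fixed point theorems for plane continua with applications}, Mem. Amer. Math. Soc. \textbf{224} (2013), no. 1053.

\bibitem[BO10]{bo10} A. Blokh, L. Oversteegen, \emph{Monotone images of Cremer Julia sets}, Houston J. Math. \textbf{36} (2010), 469--476.

\bibitem[BOT16]{bot16} A. Blokh, L. Oversteegen, V. Timorin, \emph{Non-degenerate locally connected models for plane continua and Julia sets}, arXiv:1605.02691.

\bibitem[BOT20]{bot20} A. Blokh, L. Oversteegen, V. Timorin, \emph{Cutpoints of invariant subcontinua of polynomial Julia sets}, arXiv:2010.00419.

\bibitem[BC04]{bc04} X. Buff, A. Ch\'eritat, \emph{Upper bound for the size of quadratic Siegel disks}, Invent. Math. \textbf{156} (2004), 1--24.

\bibitem[BCR26]{bcr26} X. Buff, A. Ch\'eritat, P. Roesch, \emph{Biggest bounded type Siegel disks of monic polynomials include those that stick to all critical points}, arXiv:2606.24833.

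\bibitem[Che17]{che17} D. Cheraghi, \emph{Topology of irrationally indifferent attractors}, arXiv:1706.02678.

\bibitem[CR16]{cr16} A. Ch\'eritat, P. Roesch, \emph{Herman's condition and Siegel disks of bi-critical polynomials}, Comm. Math. Phys. \textbf{344} (2016), 397--426; arXiv:1111.4629.

\bibitem[DH85]{dh85} A. Douady, J. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985), 287--343.

\bibitem[DLZ26]{dlz26} D. Dudko, Y. Luo, R. Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[DL22]{dl22} D. Dudko, M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[Her85]{her85} M. Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. \textbf{99} (1985), 593--612.

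\bibitem[Kiw04]{kiw04} J. Kiwi, \emph{Real laminations and the topological dynamics of complex polynomials}, Adv. Math. \textbf{184} (2004), 207--267.

\bibitem[McM94]{mcm94} C. McMullen, \emph{Complex dynamics and renormalization}, Princeton Univ. Press, 1994.

\bibitem[Mil06]{mil06} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton Univ. Press, 2006.

\bibitem[Pet96]{pet96} C. Petersen, \emph{Local connectivity of some Julia sets containing a circle with an irrational rotation}, Acta Math. \textbf{177} (1996), 163--224.

\bibitem[RY08]{ry08} P. Roesch, Y. Yin, \emph{The boundary of bounded polynomial Fatou components}, C. R. Math. Acad. Sci. Paris \textbf{346} (2008), 877--880.

\bibitem[Rog92]{rog92} J. T. Rogers, \emph{Is the boundary of a Siegel disk a Jordan curve?}, Bull. Amer. Math. Soc. \textbf{27} (1992), 284--287.

\bibitem[Rog98]{rog98} J. T. Rogers, \emph{Diophantine conditions imply critical points on the boundaries of Siegel disks of polynomials}, Comm. Math. Phys. \textbf{195} (1998), 175--193.

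\bibitem[SY16]{sy16} M. Shishikura, F. Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, arXiv:1608.04106.

\bibitem[Yoc95]{yoc95} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque \textbf{231} (1995).

\bibitem[Zha11]{zha11} G. Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. \textbf{185} (2011), 421--466.

\bibitem[Zha12]{zha12} G. Zhang, \emph{Polynomial Siegel disks are typically Jordan domains}, arXiv:1208.1881.

\end{thebibliography}

\end{document}
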